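\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{propo}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\pc}{\mathcal{PC}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Bi}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\id}{\operatorname{id}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cB}{\overline{B}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Post-critical sets of quadratic polynomials]{Typical orbits of quadratic polynomials: every post-critical set has zero area}
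\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{post-critical set, Lebesgue measure, renormalization, hyperbolic area}
\subjclass[2020]{Primary 37F10; Secondary 37F25, 37F50}

\begin{abstract}
We prove that the closure of the critical orbit of every complex quadratic polynomial has zero area, as conjectured by Lim. For maps with a neutral cycle this is due to Cheraghi (high type) and Lim (all rotation numbers), and the infinitely renormalizable case was open. We deduce the result from a theorem on all polynomials $z^d+c$: a forward invariant subset of the Julia set on which the map is injective has zero area. The proof of that theorem uses no a priori bounds. It studies the vector fields generated by iterates that are close to the identity near a density point.
\end{abstract}
\maketitle

\section*{Introduction}
Consider a unicritical polynomial
\[f(z):=z^d+c,\qquad d\geq 2,\]
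with Julia set $J(f)$ and \textit{post-critical set}
\[\pc(f):=\overline{\{f^n(0)\mid n\geq 1\}}.\]
By a theorem of Lyubich \cite{Ly83}, the limit set $\omega(z)$ of almost every $z\in J(f)$ lies in $\pc(f)$. Quadratic Julia sets may have positive area, both for maps with a neutral fixed point and for infinitely renormalizable maps \cite{BC12,AL22}. One would therefore like to know whether the attractor $\pc(f)$ itself can have positive area.

Most of the work on this problem concerns the maps $P_\alpha(z):=e^{2\pi\Bi\alpha}z+z^2$. For almost every $\alpha$ the whole Julia set has zero area, by Petersen and Zakeri \cite{PZ04}. Using the renormalization scheme of Inou and Shishikura, Cheraghi proved that $\pc(P_\alpha)$ has zero area when $\alpha$ is of high type, in \cite{Ch13} for Brjuno numbers and in \cite{Ch19} for the others. Lim \cite{Li26a} recently removed all conditions on $\alpha$, by means of the pseudo-Siegel bounds of Dudko and Lyubich \cite{DL22}. He conjectured that the same holds for every quadratic polynomial \cite[\S1.5]{Li26a}. The remaining maps are infinitely renormalizable. For these the conjecture was known under McMullen's robustness condition \cite{Mc94}, which fails in general. We prove the conjecture.

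\begin{mainthm}\label{T:area}
For every quadratic polynomial $f$, the set $\pc(f)$ has zero area.
\end{mainthm}

One cannot ask for Hausdorff dimension less than two, by \cite{CDY}. Lyubich's theorem and Poincar\'e recurrence give the following consequence.

\begin{maincor}\label{C:recurrence}
For every quadratic polynomial $f$, the recurrent points in $J(f)$ form a set of zero area, and $J(f)$ carries no absolutely continuous invariant probability measure.
\end{maincor}

Theorem~\ref{T:area} comes from a statement with no arithmetic or combinatorial hypothesis, valid in every degree.

\begin{mainthm}\label{T:injective}
Let $f(z)=z^d+c$, and let $E\subseteq J(f)$ be a measurable set such that $f(E)\subseteq E$ and $f$ is injective on $E$. Then $E$ has zero area.
\end{mainthm}

The closest earlier results rest on the hyperbolic area argument that Ye \cite{Ye26} introduced to reprove Sullivan's theorem on wandering domains. With it, Petersen \cite{Pe26} showed that the intersection of the nested little Julia sets about the critical value has zero area. Lim \cite{Li26b} showed, for all rational maps, that the dynamics on a set $E$ as above is conservative, and asked whether $E$ must have zero area. Theorem~\ref{T:injective} answers this question for unicritical polynomials. We do not treat maps with several critical points.

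Theorem~\ref{T:injective} implies that the intersection of all the cycles of little Julia sets of an infinitely renormalizable $z^d+c$ has zero area (Corollary~\ref{C:core}). Together with the Mother Hedgehog of \cite{DL22}, it gives a new proof of the zero area theorems of Cheraghi and Lim for $P_\alpha$. It also restricts the limit sets of typical orbits.

\begin{mainthm}\label{T:limit}
Let $f(z)=z^d+c$. For almost every $z\in J(f)$, the set $\omega(z)$ contains either the critical point or two distinct points with the same image.
\end{mainthm}

In particular, for every irrational $\alpha$, almost every orbit in $J(P_\alpha)$ has limit set $\pc(P_\alpha)$. This special case is proved in \cite{Ch13} for high type, and can also be obtained by combining \cite{Li26a} and \cite{Li26b}.

To prove Theorem~\ref{T:injective} we magnify the plane about a density point of $E$. A variant of Ye's argument shows that at every small scale some iterate of $f$ is close to the identity (Section~\ref{S:returns}). The first such iterate follows a holomorphic vector field. If these fields are nearly constant at successive scales, the maximum principle produces disks of definite size in the Fatou set, which is impossible (Section~\ref{S:area}). The main work, postponed to Section~\ref{S:fields}, is to exclude the other fields. Such a field has a separatrix with $E$ on both sides. Since $f$ has a single critical orbit, the return map on one of the two sides must drift across the flow lines, and this is incompatible with the returns found at the next scale.

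Several tools have classical sources. Vector fields were used to approximate iterates of $P_\alpha$ in \cite{BC12}. The closed curves of Section~\ref{S:area} are modeled on the quasi-invariant curves of P\'erez-Marco \cite{PM95}. The last step of Section~\ref{S:fields} is a perturbed form of the known inequalities between the invariants of a parabolic point and the number of critical orbits it attracts, compare \cite{Be02,BE02}.

\subsection*{Frequently used notations}
\begin{itemize}
\item[--] $\Bi$ is the imaginary unit, while $i$ indexes sequences.
\item[--] $B(y,r)$ and $\cB(y,r)$ are open and closed Euclidean disks, and $\dd:=B(0,1)$.
\item[--] $f^n$ is the $n$-th iterate and $c_n:=f^n(0)$. The critical values of $f^n$ in $\cc$ are $c_1,\dots,c_n$.
\item[--] $G$ is the Green's function of the filled Julia set.
\item[--] $\|h\|:=|h(0)|+|h'(0)-1|$, for $h$ holomorphic near $0$.
\end{itemize}

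\section{Preliminaries on rescaling}\label{S:prelim}
If $J(f)$ is disconnected then $f$ is hyperbolic and $J(f)$ has zero area. So we assume that $J(f)$ is connected. The function $G$ is continuous, vanishes exactly on the filled Julia set, and satisfies $G\circ f=d\cdot G$. For $t\geq0$ the set $\{G>t\}$ is connected and unbounded, and for $t>0$ the set $\{G<t\}$ is a Jordan domain. Throughout, $E$ is a set as in Theorem~\ref{T:injective}.

\subsection{Zooms}
To avoid repeated extraction of subsequences, we fix a non-principal ultrafilter on $\mathbb{N}$. Limits in $i$, and the symbols $O$ and $o$, are taken along it. A statement about objects depending on $i$ is asserted for a set of indices in the ultrafilter. Thus bounded sequences of numbers, and locally bounded sequences of holomorphic maps, converge. Convergence of maps is locally uniform. We often use the \textit{diagonal argument}: if each of countably many requirements holds in this sense, then the first $k(i)$ of them hold at $i$, provided $k(i)\to\infty$ slowly enough.

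A \textit{zoom} is a sequence of affine coordinates $z=x_i+r_i\zeta$, with $r_i\in\cc\setminus\{0\}$. An \textit{iterate} is a sequence $f^{n_i}$ with $n_i\geq1$. Once a zoom is given, we express all maps, points and sets in the coordinate $\zeta$, keep their names, and drop the index $i$. Objects that do not depend on $i$ are called \textit{fixed}. A zoom is \textit{dense} if
\[\area(B(0,R)\setminus E)\to0\quad\text{for every fixed }R.\]
This forces $r_i\to 0$. A zoom centered at a density point of $E$ is dense as soon as $r_i\to0$.

\begin{lem}\label{L:koebe}
Suppose that $f^b$ converges to a univalent map on a domain $\Omega$. Then, on each fixed compact subset of $\Omega$, all the maps $f^j$ with $0\leq j\leq b$ are univalent. If $\Omega=\cc$, then
\[\frac{f^j(\zeta)-f^j(0)}{(f^j)'(0)}\to\zeta,\qquad\text{uniformly in }0\leq j\leq b.\]
\end{lem}
\begin{proof}
Write $f^b=f^{b-j}\circ f^j$, and apply the Koebe distortion theorem.
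\end{proof}

\begin{lem}\label{L:dense}
In a dense zoom, let $\vfi:\Omega\to\cc$ be the limit of an iterate $f^n$ on a domain $\Omega$. Then $\vfi$ has no fixed point with $|\vfi'|<1$, and $\vfi$ is constant or injective.
\end{lem}
\begin{proof}
At such a fixed point, $f^n$ would map a fixed disk compactly into itself. This disk would lie in the Fatou set and miss $E$. If $\vfi$ is neither constant nor injective, then on some fixed disk $f^n$ has two inverse branches with disjoint images, both with univalent limits. By density, some point has both of these preimages in $E$. But $f^n$ is injective on $E$.
\end{proof}

\subsection{Generators and their fields}
Let $g=f^q$ be an iterate with $g\to\id$ on $\cc$. We call $g$ a \textit{generator} if no iterate $f^j$ with $1\leq j<q$ tends to $\id$. By Lemma~\ref{L:koebe}, this means that there is a fixed $\eta>0$ with $\|f^j\|>\eta$ for all $1\leq j<q$.

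Whether or not it is a generator, we say that $g$ has \textit{field} $X$ if $X\not\equiv0$ is entire and
\[(g-\id)/s\to X\quad\text{for some positive numbers }s\to0.\]
A \textit{symmetry} of $X$ is a non-constant affine map $\sigma$ with $X\circ\sigma=\sigma'X$.

\begin{lem}\label{L:symmetry}
Let $g=f^q$ have field $X$. Every non-constant affine limit of an iterate is a symmetry of $X$. If $0\leq j<q$, and points $z$ and $f^j(z)$ converge to points where $X\neq0$, then $f^j$ converges to a symmetry of $X$.
\end{lem}
\begin{proof}
Divide the identity
\begin{equation}\label{E:commute}
f^j\circ g-f^j=(g-\id)\circ f^j
\end{equation}
by $s$ to get the first statement. In the second, \eqref{E:commute} and Lemma~\ref{L:koebe} give $(f^j)'(z)X(z)=(1+o(1))X(f^j(z))$. So $(f^j)'(z)$ has a finite non-zero limit, and $f^j$ converges to a non-constant affine map.
\end{proof}

\section{Returns close to the identity}\label{S:returns}
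\subsection{Hyperbolic area}
Let $D_n:=\{G<d^{-n}\}$. Let $\nu_n$ be the hyperbolic area of $D_n$, for curvature $-1$, restricted to $E$. These are finite measures and they increase with $n$. Put $\kappa:=2\pi(d-1)$.

\begin{lem}\label{L:area}
We have $\nu_{n+1}(E)\leq\nu_n(E)+\kappa$. For every measurable $\psi:E\to[0,1]$,
\[\Big|\int(\psi\circ f-\psi)\,d\nu_n\Big|\leq\kappa.\]
\end{lem}
\begin{proof}
Suitable Riemann maps turn $f:D_{n+1}\to D_n$ into $w\mapsto w^d$ on $\dd$. So the area of $D_{n+1}$ exceeds the pull-back of the area of $D_n$ by a positive measure of total mass
\[\lim_{r\to1}4\pi\Big(\frac{r^2}{1-r^2}-\frac{d\,r^{2d}}{1-r^{2d}}\Big)=\kappa.\]
As $f$ maps $E$ injectively into $E$, we obtain
\[\int\psi\circ f\,d\nu_n\leq\int\psi\circ f\,d\nu_{n+1}\leq\int\psi\,d\nu_n+\kappa.\]
Apply this to $1$, $\psi$ and $1-\psi$.
\end{proof}

\begin{lem}\label{L:visits}
Let $A$ be measurable. Suppose that, for every $z\in E$, there are at most $M$ times $0\leq j<L$ with $f^j(z)\in A$. Then, for $n<n'$,
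\[(\nu_{n'}-\nu_n)(A)\leq\kappa M\Big(2+\frac{n'-n}{L}\Big).\]
\end{lem}
\begin{proof}
The function $\psi:=\sum_{j=0}^{L-1}(1-j/L)\,1_A\circ f^j$ satisfies $0\leq \psi\leq M$ on $E$, and
\[1_A=\psi-\psi\circ f+\frac1L\sum_{j=1}^L1_A\circ f^j\leq\psi-\psi\circ f+\frac ML.\]
Integrate against $\nu_{n'}-\nu_n$, which has mass at most $\kappa(n'-n)$, and use Lemma~\ref{L:area}.
\end{proof}

By the $1/4$-theorem, the hyperbolic area density of a simply connected domain that omits a point $a$ is at least $1/(4|\zeta-a|^2)$. Hence, in a dense zoom,
\begin{equation}\label{E:blow}
\nu_n(U)\to\infty\quad\text{if $U$ is a fixed disk about a limit of points outside $D_n$.}
\end{equation}

\subsection{Existence of returns}
\begin{propo}\label{P:return}
In every dense zoom, some iterate tends to the identity on $\cc$.
\end{propo}
\begin{proof}
Suppose not. By the diagonal argument there are fixed $R,\eps>0$ such that
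\begin{equation}\label{E:far}
\sup_{B(0,R)}|f^n-\id|>\eps\quad\text{for all }n\geq1.
\end{equation}
Moving the center by $o(1)$, we assume that $0\in E$. For fixed $\rho\geq8R$, let $n(\rho)$ be the first $n$ for which the conformal radius of $D_n$ at $0$ is at most $\rho$. It is finite because $0\in J(f)$, and positive because $r_i\to0$.
\medskip

{\em Step 1. The conformal radius of $D_{n(\rho)}$ tends to $\rho$.}

Write $n=n(\rho)$. The Carath\'eodory limit $\Omega'$ of $(D_{n-1},0)$, which may be $\cc$, has conformal radius at least $\rho$. If the claim fails, then $\Omega'$ contains a limit of points outside $D_n$. For a small disk $U$ about it, $\nu_{n-1}(U)$ is bounded while $\nu_n(U)\to\infty$ by \eqref{E:blow}. This contradicts Lemma~\ref{L:area}.

So $(D_{n(\rho)},0)$ converges to a simply connected domain $\Omega_\rho\supseteq B(0,2R)$ of conformal radius $\rho$. These domains increase strictly with $\rho$.
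\medskip

{\em Step 2. If $\rho_0>\rho_1>\rho_2\geq 8R$ and $n_k:=n(\rho_k)$, then $n_1-n_0=o(n_2-n_1)$.}

Otherwise $n_2-n_1=O(L)$, where $L:=n_1-n_0$. Take a closed disk $U\subset\Omega_{\rho_1}$ centered on $\partial\Omega_{\rho_2}$. Then $(\nu_{n_2}-\nu_{n_1})(U)\to\infty$. By Lemma~\ref{L:visits}, there is $z\in U$ for which the number of times $1\leq j<L$ with $f^j(z)\in U$ tends to infinity.

For $j\leq L$ we have $f^j(D_{n_1})\subseteq D_{n_0}$. By the Schwarz--Pick lemma, those of these maps for which $f^j(U)$ meets $U$ are uniformly bounded on compact subsets of $\Omega_{\rho_1}$. So we can select return times $j<j'$ of $z$ such that $f^j$ and $f^{j'}$ have the same limit $\vfi$. It takes a value in $U$, hence is not constant by Lemma~\ref{L:dense}. The iterate $f^{j'-j}$ also converges on $\Omega_{\rho_1}$, and its limit $\chi$ satisfies $\chi\circ\vfi=\vfi$ near $\lim z$. So $\chi=\id$, contrary to \eqref{E:far}.
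\medskip

{\em Step 3. A semigroup of limits.}

Put $\Omega:=\Omega_{9R}$, $n:=n(9R)$ and $\ell:=n-n(10R)$. Let $1\leq j=O(\ell)$. By Step 2, $n+j<n(\rho)$ for each fixed $\rho\in[8R,9R)$. Hence $D_{n+j}$ also converges to $\Omega$. Now $f^j(D_{n+j})=D_n$. So if $f^j(F)$ meets $F$ for some fixed compact $F\subset\Omega$, then $f^j$ converges to a self-map of $\Omega$.

Let $\cS$ be the set of all self-maps obtained in this way. It is a commutative semigroup, and its elements are injective by Lemma~\ref{L:dense}. Subtracting times, we see that of any two distinct elements of $\cS$, one is the composition of the other with an element of $\cS$. No element has a fixed point. Indeed, by Lemma~\ref{L:dense} it would be a rotation of $\Omega$, and one of its powers would violate \eqref{E:far}.
\medskip

{\em Step 4. There is an open set $U\subseteq\Omega$, of infinite hyperbolic area in $\Omega$, with $\vfi(U)\cap U=\varnothing$ for all $\vfi\in\cS$.}

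If $\cS$ is empty, take $U=\Omega$. Otherwise we pass to the direct limit, as in \cite{Co81}. Let $\hat\Omega$ be the quotient of $\Omega\times\cS$ in which $(z,\vfi)\sim(z',\psi)$ when $\psi(z)=\vfi(z')$. It is a directed union of copies of $\Omega$, hence a simply connected non-compact Riemann surface. We identify it with $\cc$ or $\dd$. The domain $\Omega$ embeds by $z\mapsto(\vfi(z),\vfi)$, and each $\psi\in\cS$ extends to the automorphism $(z,\vfi)\mapsto(\psi(z),\vfi)$.

By Step 3, $\cS\cup\{\id\}\cup\cS^{-1}$ is an abelian group. It acts freely, since an element that fixes $(z,\vfi)$ also fixes $z$. It is discrete by \eqref{E:far}. So it acts properly discontinuously.

If $\Omega=\hat\Omega$, this is a cyclic Fuchsian group. The quotient is an annulus or a punctured disk, and we take for $U$ the interior of a fundamental domain. If $\Omega\neq\hat\Omega$, take a small disk about a boundary point of $\Omega$ in $\hat\Omega$, disjoint from its other translates, and let $U$ be its intersection with $\Omega$. Then $U$ contains a round disk that touches $\partial\Omega$ at some point $a$. The integral of $|\zeta-a|^{-2}$ over this disk diverges, so $U$ has infinite area.
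\medskip

{\em Step 5. The contradiction.}

Choose a compact $F\subset U$ with hyperbolic area greater than $4\kappa+1$ in $\Omega$. Then choose $\rho>10R$ so large that the area of $F$ in $\Omega_\rho$ is less than $1$. By density, $(\nu_n-\nu_{n(\rho)})(F)>4\kappa$. By Step 2, $n-n(\rho)\leq2\ell$. By Steps 3 and 4, $f^j(F)\cap F=\varnothing$ for $1\leq j\leq\ell$. This contradicts Lemma~\ref{L:visits} with $M=1$ and $L=\ell$.
\end{proof}

\section{Area of the post-critical set}\label{S:area}
Our main technical result is the following proposition. Its proof occupies Section~\ref{S:fields}, which uses from the present section only Lemma~\ref{L:curve}.

\begin{propo}\label{P:main}
In a dense zoom every generator has a field, and this field is a polynomial of degree at most two.
\end{propo}

\subsection{Closed curves}
A return close to the identity forces $G$ to be small on one side of an orbit, even far from the scale at which the return is seen.

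\begin{lem}\label{L:curve}
Suppose that, in some zoom, $f^b\to\id$ and $g:=f^q\to\lambda\zeta+\mu$ on $\cc$, where $q<b$ and $|\lambda-1|,|\mu-1|\leq1/100$. Let $\gamma$ be a piecewise smooth path from $z^-$ to $z^+$ that passes through $0$. It may depend on $i$ and need not stay bounded. Assume that, at each $z\in\gamma$, the vector $g(z)-z$ is non-zero and the oriented angle from it to the tangent of $\gamma$ lies in $[\pi/4,3\pi/4]$. Then, for every fixed integer $M\geq0$,
\[\min\{G(z^-),G(z^+)\}\leq d^{-Mb}\max_{\cB(0,3)}G.\]
\end{lem}
\begin{proof}
For $0\leq j<b$, join $f^j(0)$ to $f^{j'}(0)$ by an oriented segment, where $j'\in[0,b)$ is congruent to $j+q$ modulo $b$. Since $j\mapsto j'$ is a permutation, these edges form a cycle $\Gamma$.

Let $y\to0$ satisfy $f^b(y)=0$. The $j$-th edge ends at $f^j(g(0))$ or at $f^j(g(y))$. By Lemma~\ref{L:koebe}, uniformly in $j$, it is the vector $(f^j)'(0)(\mu+o(1))$, and each of its points is $z=f^j(\zeta)$ for some $\zeta$ within $o(1)$ of $[0,\mu]$. At this point,
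\[g(z)-z=f^j(g(\zeta))-f^j(\zeta)=(f^j)'(0)\big(\mu+(\lambda-1)\zeta+o(1)\big).\]
So each edge makes an angle less than $1/10$ with $g(z)-z$, at each of its points. Moreover, as $f^{(M+1)b}$ maps $\cB(0,2)$ into $\cB(0,3)$,
\[t:=\max_\Gamma G\leq d^b\max_{\cB(0,2)}G\leq d^{-Mb}\max_{\cB(0,3)}G.\]

Suppose that $G(z^\pm)>t$. For each $i$, translate $\gamma$ very slightly, so that it crosses the first edge, avoids the vertices of $\Gamma$, and has no corner on $\Gamma$. By the angle condition, all crossings of $\gamma$ with $\Gamma$ are transverse and have the same sign. So $\Gamma$ has different winding numbers about the two ends of $\gamma$. But both ends lie in the connected set $\{G>t\}$, which is disjoint from $\Gamma$.
\end{proof}

\subsection{Injective invariant sets}
\begin{proof}[Proof of Theorem~\ref{T:injective}]
Assume that $\area E>0$, and let $x\in E$ be a non-periodic density point. Put $\eps:=1/1000$. For $r>0$, let $q(r)$ be the least $j\geq1$ with
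\[|f^j(x)-x|\leq\eps r\quad\text{and}\quad|(f^j)'(x)-1|\leq\eps.\]
It exists by Proposition~\ref{P:return}. Starting from $r_0:=1$, define
\[q_k:=q(r_k),\qquad t_{k+1}:=f^{q_k}(x)-x,\qquad r_{k+1}:=|t_{k+1}|.\]
Then $0<r_{k+1}\leq\eps r_k$ and $q_k<q_{k+1}$. Set
\[m_k:=\min_{|y-x|\leq10r_k}\ \max_{\cB(y,3r_k)}G.\]
We claim that $m_k\leq m_{k+1}$ for all large $k$. Since $m_k\to G(x)=0$, it follows that $m_k=0$ for all large $k$. Then $B(x,13r_k)$ contains a disk of radius $3r_k$ in the interior of the filled Julia set. This disk misses $E$, contrary to the choice of $x$.

Suppose that the claim fails along a sequence $k=k_i\to\infty$, and put $g:=f^{q_k}$. Consider first the dense zoom $z=x+t_k\zeta$. The iterate given by Proposition~\ref{P:return} has time at least $q_k$. By Lemma~\ref{L:koebe}, $f^{q_{k-1}}$ converges to $\lambda\zeta+1$ with $|\lambda-1|\leq\eps$, and $g$ converges to an affine map $\vfi$. If $\vfi\neq\id$, put $X:=\vfi-\id$. If $\vfi=\id$, then $g$ is a generator by the minimality of $q_k$, and we let $X$ be its field. In both cases, by Proposition~\ref{P:main} and \eqref{E:commute}, $X$ is a non-zero polynomial of degree at most two with
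\[X(\lambda\zeta+1)=\lambda X(\zeta).\]
Degree two would force $\lambda=1$ and make $X$ periodic, which is absurd. So $X$ is a multiple of $1+(\lambda-1)\zeta$. In the original coordinate this gives
\begin{equation}\label{E:shift}
|g(z)-z-t_{k+1}|\leq r_{k+1}/50\quad\text{on }\cB(x,13r_k).
\end{equation}

Let $y$ realize the minimum $m_{k+1}$. Let $u:=t_{k+1}/r_{k+1}$, and let $z^\pm$ maximize $G$ on $\cB(x\pm10\Bi ur_k,3r_k)$. Then $G(z^\pm)\geq m_k$. By \eqref{E:shift} and $|y-x|\leq r_k/100$, the broken line from $z^-$ through $y$ to $z^+$ satisfies the angle condition of Lemma~\ref{L:curve}.

Now use the dense zoom $z=y+t_{k+1}\zeta$. Proposition~\ref{P:return} gives $f^b\to\id$, and necessarily $b\geq q_{k+1}>q_k$. By Lemma~\ref{L:koebe}, $g$ converges to an affine map whose derivative is within $\eps$ of $1$ and whose value at $0$ is within $10\eps$ of $1$. Lemma~\ref{L:curve} with $M=0$ yields $m_k\leq m_{k+1}$, a contradiction.
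\end{proof}

\subsection{Post-critical sets}
Let $f(z)=z^d+c$ be infinitely renormalizable, with periods $p_n\to\infty$ and little Julia sets $J_n\ni0$. We use the following standard facts, see \cite[Chapter 7]{Mc94} and \cite{In02}. The sets $f^j(J_n)$, $0\leq j<p_n$, lie in $J(f)$ and are permuted cyclically by $f$. Any two of them share at most one point. The map $f$ is injective on $f^j(J_n)$ for $0<j<p_n$.

\begin{cor}\label{C:core}
The set $\mathcal{J}:=\bigcap_n\bigcup_{j=0}^{p_n-1}f^j(J_n)$, which contains $\pc(f)$, has zero area.
\end{cor}
\begin{proof}
Let $F:=\bigcap_nJ_n$. Let $Z$ be the countable set of points whose orbit contains a common point of two little Julia sets of the same level. If two distinct points of $\mathcal{J}\setminus Z$ have the same image, then at each level they lie in the same little Julia set, which must be $J_n$. So both lie in $F$. Theorem~\ref{T:injective} therefore applies to
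\[E:=\mathcal{J}\setminus\Big(Z\cup\bigcup_{k\geq0}f^{-k}(F)\Big).\]
A point of $F\setminus Z$ never returns to $F$, because $p_n\to\infty$. So $f(F\setminus Z)\subseteq E$. Since preimages of null sets are null, $F$ and then $\mathcal{J}$ have zero area.
\end{proof}

For neutral maps we use the following result of Dudko and Lyubich \cite[Theorem 1.2]{DL22}. For every irrational $\alpha$ there is a compact set, the Mother Hedgehog, which contains the critical point and which $P_\alpha$ maps homeomorphically onto itself. Hence
\begin{equation}\label{E:mother}
P_\alpha\text{ is injective on }\pc(P_\alpha).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:area}]
If the critical orbit escapes, or $f$ has an attracting or parabolic cycle, then $\pc(f)$ is countable.

For irrational $\alpha$ we have $\pc(P_\alpha)\subseteq J(P_\alpha)$, so this set has zero area by \eqref{E:mother} and Theorem~\ref{T:injective}. If $f$ has an irrationally neutral cycle, then some iterate has a quadratic-like restriction about $0$ that is quasiconformally conjugate to such a $P_\alpha$ \cite{DH85}. Quasiconformal maps and polynomials preserve null sets, so $\pc(f)$ has zero area.

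Suppose that all cycles are repelling. If $f$ is at most finitely renormalizable, then $J(f)$ has zero area by the theorem of Lyubich and Shishikura \cite{Ly91,Sh95}, and $\pc(f)\subseteq J(f)$. Otherwise Corollary~\ref{C:core} applies.
\end{proof}

Almost every recurrent point $z\in J(f)$ satisfies $z\in\omega(z)\subseteq\pc(f)$, so Corollary~\ref{C:recurrence} follows.

\section{Accumulation on the critical point}
\begin{proof}[Proof of Theorem~\ref{T:limit}]
Suppose that $z\in J(f)$, that $0\notin\omega(z)$, and that $f$ is injective on $\omega(z)$. By compactness, $f$ is injective on a neighborhood $U$ of $\omega(z)$. We may take for $U$ a finite union of disks with rational centers and radii. The orbit of $z$ enters the set
\[E_U:=\{y\in J(f)\mid f^n(y)\in U\text{ for all }n\geq0\},\]
which has zero area by Theorem~\ref{T:injective}. There are countably many such $U$, and the iterated preimages of each $E_U$ have zero area.
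\end{proof}

For irrational $\alpha$ and almost every $z\in J(P_\alpha)$ we have $\omega(z)\subseteq\pc(P_\alpha)$. By \eqref{E:mother} and Theorem~\ref{T:limit}, $\omega(z)$ contains the critical point. Being closed and forward invariant, it equals $\pc(P_\alpha)$.

\section{The field of a generator}\label{S:fields}
Let $g=f^q$ have field $X$, with $(g-\id)/s\to X$, and put $T:=q/s$. By the convergence of Euler's method, if $ms\to t\in\mathbb{R}$ then $g^m$ converges to the time $t$ map of $\dot\zeta=X(\zeta)$, wherever that map is defined. For $m<0$ we use the branch of $g^{-1}$ that is close to the identity.

\subsection{The models}
The \textit{models} are the fields $e^\zeta$ and $\zeta^k$, $k\geq3$. For these we put
\[W(\zeta):=-e^{-\zeta}\quad\text{and}\quad W(\zeta):=-\zeta^{1-k}/(k-1),\]
respectively. Then $W'X=1$, so the flow is the lift of $W\mapsto W+t$. The map $W:\{X\neq0\}\to\cc\setminus\{0\}$ is a connected covering with at least two sheets. Its deck transformations are exactly the symmetries of $X$. They are generated by $\zeta+2\pi\Bi$, or by $e^{2\pi\Bi/(k-1)}\zeta$.

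The components of $\{\Re W>0\}$ are the \textit{attracting petals}, and those of $\{\Re W<0\}$ are the \textit{repelling petals}. The upper half $\{\Im W>0\}$ and the lower half $\{\Im W<0\}$ of a repelling petal flow into two different attracting petals.

\begin{lem}\label{L:model}
Let $g$ have a field $X$ that is transcendental, or is a polynomial of degree $k\geq3$. Then there is a zoom in which $g$ has field $e^\zeta$, or $\zeta^k$, respectively. If the first zoom is dense and $g$ is a generator in it, the same holds in the new zoom.
\end{lem}
\begin{proof}
There are affine maps $\alpha_l$ such that positive multiples $X_l$ of $(X\circ\alpha_l)/\alpha_l'$ converge to the model as $l\to\infty$. For a polynomial, take $\alpha_l(\zeta)=\rho_l\zeta$ with $\rho_l\to\infty$ along a suitable ray. For transcendental $X$, the Wiman--Valiron theorem \cite{Ha74} provides $z_l\to\infty$ and $N_l\to\infty$ such that $X(z_le^{\zeta/N_l})/X(z_l)\to e^\zeta$ locally uniformly. Take $\alpha_l(\zeta)=z_l+z_l(\zeta+\Bi\theta_l)/N_l$, with suitable $\theta_l\in[0,2\pi]$.

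Compose the zoom with $\alpha_{l(i)}$, where $l(i)\to\infty$ slowly. Then $g$ has the model as its field, and density is preserved.

There is $\eta\in(0,1)$ such that, for large $l$, all symmetries $\sigma\neq\id$ of $X_l$ satisfy $\|\sigma\|>\eta$. Otherwise, suitable powers of symmetries tending to $\id$ would converge to symmetries of the model with any prescribed small value of $\|\cdot\|$, and these do not exist. Suppose that $g$ is a generator. For fixed large $l$, Lemma~\ref{L:symmetry} shows that $\|f^j\|>\eta$ for all $1\leq j<q$, in the zoom composed with $\alpha_l$. This passes to the diagonal.
\end{proof}

\begin{lem}\label{L:split}
Let $g$ have a model field and let $ms\to t>0$. Let $\Delta$ be a fixed domain in a repelling petal which meets $\{\Im W=0\}$ and on which $\Re W>-t$. Then $g^m$ is not univalent on $\Delta$.
\end{lem}
\begin{proof}
Off $\{\Im W=0\}$, the map $g^m$ converges to the time $t$ map. If it were univalent, it would converge on all of $\Delta$ by Koebe's theorem, to a map $\vfi$ with $W\circ\vfi=W+t$. The connected set $\vfi(\Delta)$ would lie in $\{\Re W>0\}$ and meet two different attracting petals.
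\end{proof}

The next lemma is a version of Fatou's theorem that attracting petals contain critical orbits. Its second part uses that $f$ has only one.

\begin{lem}\label{L:petal}
Let $g=f^q$ have a model field, and let $\Pi,\Pi'$ be attracting petals.
\begin{itemize}
\item[i.] There is $n$, with $1\leq n=O(T)$, such that $c_n\in\Pi$ and $W(c_n)\to1$.
\item[ii.] Let $n,n'=O(T)$, and suppose that $c_n$ and $c_{n'}$ converge to points of $\Pi$ and $\Pi'$. Let $j\in[0,q)$ be congruent to $n'-n$ modulo $q$. Then $f^j$ converges to the symmetry that takes $\Pi$ to $\Pi'$. In particular, if $g$ is a generator and $\Pi=\Pi'$, then $n\equiv n'$ modulo $q$.
\end{itemize}
\end{lem}
\begin{proof}
{\em Part i.} Let $ms\to2$ and $U:=\Pi\cap\{|W-1|<\eta\}$, with $0<\eta<1$ fixed. Near a point in the upper half of $U$, a branch of $g^{-m}$ converges to the time $-2$ map. Suppose that $U$ contains no critical value of $g^m$. Then this branch extends univalently to $U$, and converges there to a map $h$ with $W\circ h=W-2$. So $g^m$ is univalent on a fixed disk about a point where $W=-1$, contrary to Lemma~\ref{L:split}. Hence $U$ contains some $c_n$ with $1\leq n\leq mq$. Let $\eta\to0$ slowly.
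\medskip

{\em Part ii.} Choose $m,m'\geq0$, both $O(1/s)$, with $n+mq+j=n'+m'q$. Then $f^j$ maps $g^m(c_n)$ to $g^{m'}(c_{n'})$. These converge to points of $\Pi$ and $\Pi'$, and Lemma~\ref{L:symmetry} applies.
\end{proof}

\subsection{Existence of the field}
The following proof is a rescaling argument in the manner of Zalcman \cite{Za75}.

\begin{lem}\label{L:field}
Every generator has a field.
\end{lem}
\begin{proof}
Let $g=f^q$, with $\|f^j\|>\eta$ for $1\leq j<q$, and put $u:=g-\id$. Fix $R>1$, and then an integer $N\geq3$ with $2\pi(R+2)/(N-1)<\eta$. Call a second zoom \textit{small} if, in the first zoom, its center lies in $\cB(0,R+1+o(1))$ and its scale tends to $0$.

We claim that in no small zoom does $g$ have a field which is transcendental or a polynomial of degree $k\geq N$. Otherwise, Lemma~\ref{L:model} gives a zoom in which $g$ has field $e^\zeta$ or $\zeta^k$. It is again small if $l(i)$ grows slowly. By Lemma~\ref{L:petal}, some $f^j$ with $1\leq j<q$ converges there to $\zeta+2\pi\Bi$ or to $e^{2\pi\Bi/(k-1)}\zeta$. By Lemma~\ref{L:koebe}, in the first zoom $f^j$ converges to a rotation about a point of $\cB(0,R+1)$, by the angle $0$ or $2\pi/(k-1)$. Then $\|f^j\|<\eta$, and the claim follows.

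In a small zoom, the derivative of $g-\id$ still tends to $0$. So whenever positive multiples of $g-\id$ converge there to a non-constant entire function, that function is a field of $g$.

Suppose that $u$ has a zero $z\in \cB(0,R+1)$ of order $k\geq N$, and let $\rho$ be extremely small. If $k$ is bounded, the zoom $z+\rho\zeta$ gives a multiple of $\zeta^k$ as a field. If $k\to\infty$, the zoom $z+\rho(1+\zeta/k)$ gives a multiple of $e^\zeta$. Both are excluded. So the equation
\[|u^{(N)}(z)|=\sum_{k=0}^{N-1}\Lambda(z)^{N-k}|u^{(k)}(z)|\]
defines a continuous function $\Lambda\geq0$ on $\cB(0,R+1)$. By Gronwall's inequality, on a fixed disk where $\Lambda$ is bounded, the values of $\sum_{k<N}|u^{(k)}|$ at any two points have bounded ratio.

Suppose that $\max_{\cB(0,R)}\Lambda\to\infty$. Let $z$ maximize $(R+1-|z|)\Lambda(z)$, and pass to the small zoom $z+\zeta/\Lambda(z)$. The new function $\Lambda$ equals $1$ at $0$, and is at most $2$ on every fixed disk. So, after division by $\sum_{k<N}|u^{(k)}(0)|$, the new function $u$ converges to an entire function $Y$ with $|Y^{(N)}(0)|=1$. This contradicts the claim.

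Hence $\Lambda$ is bounded on $\cB(0,R)$, and some positive multiple of $u$ converges on $B(0,R)$ to a non-zero function. The same is then true of $u/\max_{\overline\dd}|u|$. As $R$ is arbitrary, the lemma follows.
\end{proof}

By Lemmas~\ref{L:model} and~\ref{L:field}, Proposition~\ref{P:main} reduces to the next statement.

\begin{propo}\label{P:no-model}
In a dense zoom, no generator has a model as its field.
\end{propo}

For the rest of the paper we assume that $g=f^q$ is such a generator. We fix a repelling petal. Its upper and lower halves flow into attracting petals $\Pi_+\neq\Pi_-$.

\subsection{The perturbed Fatou coordinate}
Let $\C$ be the square $\{|\Re W+10|<8,\ |\Im W|<8\}$ in the repelling petal. The following construction is standard, see \cite{Sh00}.

\begin{lem}\label{L:fatou}
There is a univalent coordinate $w$ on a fixed neighborhood of $\overline\C$ such that $w\circ g=w+1$ and $sw\to W+10$.
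\end{lem}
\begin{proof}
Work in the coordinate $(W+10)/s$. Put $h(x+\Bi y):=(1-x)\Bi y+x\,g(\Bi y)$ for $0\leq x\leq1$ and $|y|<9/s$. Extend $h$ to $|x|<9/s$ by $h(\xi+1)=g(h(\xi))$. Since the powers of $g$ converge to the flow, the differential of $h$ tends uniformly to the identity. So $h$ is a quasiconformal embedding whose Beltrami coefficient is $1$-periodic and $o(1)$.

Extend this coefficient periodically to the strip $|y|<9/s$, and by zero elsewhere. The solution $\chi$ of the Beltrami equation that fixes $0$ and $1$ commutes with $\xi\mapsto\xi+1$. The map $s\chi(\xi/s)$ fixes $s\zz$ and has dilatation tending to $1$, so it tends to the identity. Take $w:=\chi\circ h^{-1}$.
\end{proof}

From now on, points of $\C$ are identified with their $w$-coordinates. Thus $\C$ is approximately a square of side $16/s$, on which $g$ is the translation by $1$.

A \textit{branch of order $n$} on a domain $U\subseteq\C$ is a holomorphic map $H$ from $U$ to the dynamical plane such that
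\[f^n\circ H=\id,\qquad H(w+1)=g(H(w))\quad\text{whenever }w,w+1\in U.\]
Branches are univalent. If $H$ has order $n\geq1$, then $f\circ H$ has order $n-1$. If $U$ meets $U+1$, there is at most one branch of each order on $U$. This follows by induction, since $H(w+1)=f^{q-1}((f\circ H)(w))$.

\begin{lem}\label{L:translation}
Let $H$ be a branch on $U$.
\begin{itemize}
\item[i.] Fix a compact set $F\subset\{X\neq0\}$ and $\eta>0$. There is a fixed $C$ such that $|(W\circ H)'(w)/s-1|\leq\eta$ whenever $\dist(w,\partial U)\geq C$ and $H(w)\in F$.
\item[ii.] Let $U$ be convex, let $\dist(w_0,\partial U)\to\infty$, and let $H(w_0)$ converge to a point of a petal $\Pi$. Suppose that the numbers $W(H(w_0))+s(w-w_0)$, $w\in U$, stay in a fixed compact subset of $W(\Pi)$. Then, whenever $\dist(w,\partial U)\to\infty$,
\[H(w)\in\Pi\quad\text{and}\quad W(H(w))=W(H(w_0))+s(w-w_0)+o(1).\]
\end{itemize}
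\end{lem}
\begin{proof}
If $\dist(w,\partial U)\to\infty$ and $H(w)\in F$, then Koebe's theorem gives
\[(1+o(1))H'(w)=H(w+1)-H(w)=(1+o(1))\,sX(H(w)).\]
This proves Part i. For Part ii, integrate along $[w_0,w]$. This segment has length $O(1/s)$ and stays far from $\partial U$. By Part i, its image cannot leave a slightly larger compact subset of $\Pi$.
\end{proof}

We also use an elementary consequence of Fourier expansion. If $\psi$ is holomorphic and $1$-periodic on a horizontal strip, with $|\psi'|\leq1$, then $\psi'$ has no constant term. So
\begin{equation}\label{E:fourier}
|\psi'(w)|=O(e^{-2\pi D})\quad\text{at distance $D\geq1$ from the boundary of the strip.}
\end{equation}

Call a sequence of points $y\in\C$ \textit{good} if $\area(B(y,R)\setminus E)\to0$ for every fixed $R$, in the coordinate $w$. By density and Fubini's theorem, the mean of this area over $y\in\C$ tends to $0$. This remains true if $R\to\infty$ slowly. So there are subsets of $\C$, of relative measure tending to $1$, in which every sequence is good. In particular, we can find good points $y$ with any prescribed limit of $sy$ in the square, and with $\bar y$ good as well.

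At bounded distance from $y$, the coordinate $w$ is asymptotically affine. So Proposition~\ref{P:return} attaches to each good $y$ a time $b(y)\geq1$ with
\[f^{b(y)}(y+\xi)-y\to\xi\quad\text{on }\cc.\]
Let $\beta_y$ be the inverse of this map near $y$. It commutes with $g$. Hence, for every fixed $R$,
\begin{equation}\label{E:window}
f^{b(y)-n}\circ\beta_y\text{ is a branch of order $n$ on }B(y,R),\text{ for all }0\leq n\leq b(y).
\end{equation}

\subsection{Proof of the main proposition}
\begin{proof}[Proof of Proposition~\ref{P:no-model}]
Choose real numbers $a$ and $h$, with $sa\to0$ and $sh\to1$, such that both points $a\pm\Bi h$ are good. They are the left corners of the box
\[Q:=\{w\mid a<\Re w<a+h,\ |\Im w|<h\}.\]
Let $H_n$ denote the branch of order $n$ on $Q$, when it exists. The backward flow on a repelling petal is defined for all time. So $H_n=f^{mq-n}\circ g^{-m}$ exists whenever $n\leq mq=O(T)$. Let $n^*$ be the supremum of the orders for which $H_n$ exists. Then $T=o(n^*)$.
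\medskip

{\em Step 1. For every good $y\in\overline Q$ we have $n^*<b(y)$.}

Put $b:=b(y)$ and suppose that $H_b$ exists. By uniqueness, it equals $\beta_y$ on $Q\cap B(y,R)$ for every fixed large $R$. So $H_b(w_0)-w_0\to0$ at some $w_0\in Q$ with $\dist(w_0,\partial Q)\to\infty$. By Lemma~\ref{L:translation}-ii, in the original zoom $f^b\to\id$ on the rectangle $\{-10<\Re W<-9,\ |\Im W|<1\}$ of the repelling petal. The same holds for $f^{Mb}$, for each fixed $M$. Lemma~\ref{L:koebe}, and Lemma~\ref{L:split} with $t=10$, now give $Mb<11T$. So $b=o(T)$.

Write $b=mq+j$ with $0\leq j<q$. Then $ms\to0$, so $g^m\to\id$. Hence $f^j\to\id$ on the rectangle, and on $\cc$ by Lemma~\ref{L:koebe}. As $g$ is a generator, $j=0$. But then $f^b(y)=y+m$ with $m\geq1$, contrary to the definition of $b$.
\medskip

{\em Step 2. There is $w^*\in Q$ such that $H_{n^*}(w^*)=c_1$. It satisfies $\Re w^*\leq a+1$ and $h-|\Im w^*|\to\infty$.}

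Write $H=H_{n^*}$. On $Q\cap(Q+1)$, the map $\tilde H(w):=f^{q-1}(H(w-1))$ satisfies $f\circ\tilde H=H$. If $H$ omitted the critical value $c_1$, this lift would extend to $Q$. It would be a branch of order $n^*+1$, because $\tilde H(w+1)=f^{q-1}(H(w))=g(\tilde H(w))$. So $w^*$ exists.

The only preimage of $c_1$ is the critical point, and $H'(w^*)\neq0$. So $H$ has no holomorphic lift under $f$ near $w^*$. In particular $w^*\notin Q+1$. By Step 1, \eqref{E:window} and uniqueness, $H$ has such a lift within any fixed distance of the corners $a\pm\Bi h$. Hence the distance from $w^*$ to these corners tends to infinity.
\medskip

{\em Step 3. Two return maps.}

By Lemma~\ref{L:petal}-i, there are $n_\pm=O(T)$ with $c_{n_\pm}\in\Pi_\pm$ and $W(c_{n_\pm})\to1$. Consider the branches
\[\Psi_\pm:=f^{n_\pm-1}\circ H_{n^*}.\]
They satisfy $\Psi_\pm(w^*+k)=g^k(c_{n_\pm})$ for all integers $k\geq0$ with $w^*+k\in Q$. By Step 2, we may apply Lemma~\ref{L:translation}-ii at $w_0:=w^*+\lfloor h/2\rfloor$. Whenever $\dist(w,\partial Q)\to\infty$, it gives
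\begin{equation}\label{E:transit}
\Psi_\pm(w)\in\Pi_\pm,\qquad W(\Psi_\pm(w))=1+s(w-w^*)+o(1).
\end{equation}

Let $\theta:=\lim s\Im w^*\in[-1,1]$ and $m:=\lfloor11/s\rfloor$. Define
\[P_\pm:=g^{-m}\circ\Psi_\pm,\]
where $g^{-m}$ follows the flow from the upper half of $\Pi_+$, or from the lower half of $\Pi_-$, back to the repelling petal. This is defined when $sw$ lies in a fixed compact subset of
\[V_\pm:=\{v\mid 0<\Re v<1,\ |\Im v|<1,\ \pm(\Im v-\theta)>0\}.\]
There, $P_\pm$ is a branch of order $n^*+O(T)\leq2n^*$ with values in $\C$, and $sP_\pm(w)=sw-\Bi\theta+o(1)$. So $P_\pm'\to1$. The function $P_\pm-\id$ is $1$-periodic. By \eqref{E:fourier}, when $V_\pm$ is non-empty there are numbers $\tau_\pm$ such that, uniformly on those sets,
\begin{equation}\label{E:return}
P_\pm(w)=w+\tau_\pm+o(1),\qquad s\tau_\pm\to-\Bi\theta.
\end{equation}
\smallskip

{\em Step 4. We have $\theta=0$, $\Im\tau_+\to0$ and $\Im\tau_-\to0$.}

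Choose a sign with $\pm\theta\leq0$, and drop it from $P$, $V$ and $\tau$. Take a good $y$ with $sy\to v:=1/2\pm\Bi/8$, and put $b:=b(y)$. Both $v$ and $v+\Bi\theta$ lie in $V$, so $P$ and $P^{-1}$ are defined near $y$. If $\theta=0$, so are all their fixed powers.

Suppose that $\Im\tau\not\to0$. Fix $k$ with $k|\Im\tau|\geq100$, taking $k=1$ if $\theta\neq0$. Consider the zoom centered at $y$ in which $g(y)$ has coordinate $1$. There $g\to\zeta+1$ and $f^b\to\id$, and $b>n^*>q$. Let $z$ maximize $G$ on the disk $\cB(0,3)$ of this zoom. We have $G(z)>0$, since the open disk meets $J(f)$.

Translate $P^k(z)$ and $P^{-k}(z)$ by integers of size $O(h)$, so that their real parts are within $1$ of $\Re y$. By \eqref{E:return}, one of the resulting points, $z^+$, lies at least $90$ above $y$. The other, $z^-$, lies at least $90$ below $y$. A translation by $O(h)$ changes $G$ by a factor $d^{O(T)}$. Moreover $T=o(b)$, and $P$ has order at most $2b$ by Step 1. Hence
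\[G(z^\pm)\geq d^{-(2k+1)b}\,G(z).\]
The broken line in the coordinate $w$ from $z^-$ through $y$ to $z^+$ is nearly vertical, and $g$ moves points horizontally. This contradicts Lemma~\ref{L:curve} with $M=2k+2$.

So $\Im\tau\to0$. By \eqref{E:return}, $\theta=0$, and the argument therefore applies to both signs.
\medskip

{\em Step 5. The return maps extend to slit domains.}

Let $Q'\subset Q$ be the open square of side $h/2$ centered at $w_0$. We claim that the critical values of $g^m$ in $\Psi_\pm(Q')$ all lie in $\Psi_\pm(Q'\cap(w_0+\zz))$. Such a value is a point $c_n$ with $n=O(T)$. By \eqref{E:transit}, it converges to a point of $\Pi_\pm$ with $5/4\leq\Re W\leq7/4$. By Lemma~\ref{L:petal}-ii, $n=n_\pm+kq$ for some integer $k$. Comparing the values of $W$, we get $1/4\leq\lim sk\leq3/4$. So $c_n=\Psi_\pm(w^*+k)$, and the claim follows from the injectivity of $\Psi_\pm$.

Put
\[\Sigma_+:=\cc\setminus(\zz-\Bi[0,\infty)),\qquad\Sigma_-:=\cc\setminus(\zz+\Bi[0,\infty)).\]
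The domain $Q'\cap(w_0+\Sigma_\pm)$ is simply connected. So $P_\pm$ extends analytically to it, from the upper or the lower half of $Q'$ respectively. The extension is still a branch.

By Lemma~\ref{L:translation}-i, there is a fixed $C$ such that $|P_+'-1|\leq1/2$ at distance at least $C$ from the boundary of the upper half of $Q'$, as long as the value of $P_+$ lies in $\C$. Integrating along segments from the center of this half square, we see that the value does stay in $\C$. Then \eqref{E:fourier} and \eqref{E:return} give
\[P_+(w_0+\xi)=w_0+\xi+\tau_++o(1)+O(e^{-2\pi\Im\xi}),\]
for $|\Re\xi|\leq h/8$ and $C+1\leq\Im\xi\leq h/8$. The symmetric estimate holds for $P_-$.

Let $k_\pm:=\lfloor\Re\tau_\pm\rfloor=o(h)$. By Koebe's theorem and Step 4, the limits
\[p_\pm(\xi):=\lim\big(P_\pm(w_0+\xi)-w_0-k_\pm\big)\]
exist and are univalent on all of $\Sigma_\pm$. They commute with $\xi\mapsto\xi+1$, and
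\begin{equation}\label{E:ends}
\Im(p_\pm(\xi)-\xi)\to0\quad\text{as }\Im\xi\to\pm\infty.
\end{equation}

The images of $p_+$ and $p_-$ are disjoint. Otherwise, by Hurwitz's theorem, $P_+(w)-k_+=P_-(w')-k_-$ for some $w,w'$ at bounded distance from $w_0$. Applying $g^m$, we find that one of the points $\Psi_+(w)$, $\Psi_-(w')$ is the image of the other under $g^{|k_+-k_-|}$. This power of $g$ tends to the identity in the original zoom. But the two points converge to points of the disjoint petals $\Pi_+$ and $\Pi_-$.
\medskip

{\em Step 6. The contradiction.}

Under $\xi\mapsto e^{2\pi\Bi\xi}$, the maps $p_\pm$ project to univalent maps
\[F_+:\cc\setminus[1,\infty)\to\cc,\qquad F_-:\hat\cc\setminus[0,1]\to\hat\cc\setminus\{0\},\]
with disjoint images. By \eqref{E:ends}, $F_+$ fixes $0$ and $F_-$ fixes $\infty$, each with a multiplier of modulus one. The domain $\cc\setminus[1,\infty)$ has conformal radius $4$ at $0$, and so does the image of $F_+$. By the $1/4$-theorem, this image contains $\dd$. In the same way, the image of $F_-$ contains $\hat\cc\setminus\overline\dd$. Since the two images are open and disjoint, the image of $F_+$ is $\dd$. But $\dd$ has conformal radius $1$.
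\end{proof}

This completes the proof of Proposition~\ref{P:main}, and with it the proofs of the results stated in the Introduction.

\end{document}
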